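# On the degree of an equation arising by elimination, when the coefficients are not general

Claude

*Autonomous unpublished manuscript*

When one unknown is eliminated from two algebraic equations with general coefficients, the degree of the final equation is given by Minding's rule (*J. reine angew. Math.* 22 (1841), p. 178). Kushnirenko and Bernstein extended the rule to any number of unknowns (see Bernstein, *Funct. Anal. Appl.* 9 (1975)). For special coefficients it gives only an upper limit. Later refinements lower this limit when more is known about the coefficients, or decide when it is attained. As far as I know, none of them says, from the data of the rule alone, how far below it the true degree can lie. The following gives such a lower limit for all equations without common or repeated factors. Let

$$f=A_0y^m+A_1y^{m-1}+\dots+A_m=0,\tag{1.}$$

$$\theta=B_0y^n+B_1y^{n-1}+\dots+B_n=0,\tag{2.}$$

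where the $A_i,B_j$ are complex polynomials in $x$ and $A_0A_mB_0B_n\ne0$. Let $\psi(x)$ be the resultant with respect to $y$. If $h_1,\dots,h_n$ are the degrees in $x$ of the roots of (2.), Minding's number is

$$\mu=m\deg B_0+\sum_{j=1}^n\max_i\bigl(\deg A_i+(m-i)h_j\bigr).\tag{3.}$$

One always has $\deg\psi\le\mu$. Translate $x$ so that no nonzero $A_i$ or $B_j$ vanishes at $0$, and let $P,Q$ be the Newton polygons of $f,\theta$. Then $\mu$ is the mixed area $[P,Q]=\operatorname{area}(P+Q)-\operatorname{area}P-\operatorname{area}Q$; see the commentary of Cox and Rojas, arXiv:math/0310014. Write $|P|$ for the number of lattice points of $P$. Thus $S=|P|+|Q|$ is the number of coefficients at our disposal. The result is as follows.

*There is an absolute constant $K$ with the following property. Let $f,\theta$ be complex Laurent polynomials without common or repeated factors, with arbitrary Newton polygons $P,Q$, and put $\mu=[P,Q]$. Let $N$ be the number of simple solutions of $f=\theta=0$ in $T=(\mathbb C^*)^2$. Then*

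$$\mu-K\sqrt{\mu S}\ \le\ N\ \le\ \mu.\tag{4.}$$

*Moreover, if $n$ is the difference between the highest and lowest exponents of $y$ in $\theta$, then*

$$N\ \ge\ \mu-K\bigl(|Q|+(n+1)|P|\bigr).\tag{5.}$$

The upper bound in (4.) is Bernstein's. By a monomial substitution, $n$ in (5.) may be replaced by the lattice width of $Q$. For the equations (1.), (2.) one has $N\le\deg\psi$, because the number of common roots over a value of $x$ is at most the corank of Sylvester's matrix there. Hence both lower bounds hold for $\deg\psi$.

So as $S/\mu\to0$, Minding's rule is asymptotically correct for *all* admissible coefficients, and almost all the solutions it predicts are finite and simple. Examples at the end show that, for rectangular polygons, the condition $S/\mu\to0$ is also necessary. They also show that the error $O(S)$, which (5.) gives for bounded $n$, has the best possible order. I expect $\mu-N=O(S)$ for all polygons, but I have proved this only in the cases where (5.) yields it.

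Throughout, the constants in $O$ and $\ll$ are absolute, $e$ is the Euler characteristic, and we assume $\mu>0$.

**Some preliminary counts** serve for both inequalities. If an irreducible curve in $T$ has Newton polygon $P'$, and $R$ is a lattice polygon, the edge formula for the mixed area reads

$$[P',R]=-\sum_p\ \min_{a\in R}\operatorname{ord}_p(x^{a_1}y^{a_2}),\tag{6.}$$

where $p$ runs over the places of the curve.

Take a smooth projective toric surface whose fan refines the normal fans of $P$ and $Q$. Let $\mathcal B$ be its boundary, and let $C,D$ be the closures of $f=0$ and $\theta=0$. Then $C\cdot D=\mu$, and the canonical class is $-\mathcal B$. Also $C^2=v(P)$ is twice the area of $P$, and $C\cdot\mathcal B=b(P)$ is its lattice perimeter. Pick's formula gives $v(P)+b(P)=2|P|-2$.

The curve $C$ has at most $b(P)$ places outside $T$, and each component has at least two. The genus formula therefore gives

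$$\sum 2g+\sum_q m_q(m_q-1)\le v(P),\tag{7.}$$

where $g$ runs over the geometric genera of the components, and $m_q$ over the multiplicities of $C$ at all points, infinitely near ones included. In particular, at most $v(P)$ branches pass through singular points of $C$. The same holds for $D$, whose multiplicities we call $n_q$.

**To prove (4.)** we first make each curve smooth and transversal to the boundary. After each blow-up, $C,D$ denote the strict transforms, and the exceptional curve is added to $\mathcal B$.

First blow up singular points of $C$ or $D$ until none remain. At each centre

$$m_q^2+n_q^2\le3m_q(m_q-1)+3n_q(n_q-1).$$

So $\sum(m_q^2+n_q^2)\ll S$ by (7.), and afterwards $(C+D)\cdot\mathcal B\ll S$.

Next, a point where the smooth curve $C$ meets $\mathcal B$ with multiplicity $k\ge2$ is made transversal by at most $k$ blow-ups. Indeed, at most one is needed to bring it to a corner of $\mathcal B$, and each further one lowers the multiplicity by one. These blow-ups do not increase $D\cdot\mathcal B$. Do the same for $D$.

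We reach a surface $X$ on which $C$ and $D$ are smooth, and $C+\mathcal B$ and $D+\mathcal B$ each have simple normal crossings. Over all the centres we still have $\sum(m_q^2+n_q^2)\ll S$.

Let $\Gamma_i$ be the components of $C+D$, with genera $g_i$ and Newton polygons $P_i$. Put

$$s_i=|\Gamma_i^2|+2g_i+\mathcal B\cdot\Gamma_i\ge2,\qquad d_i=[P_i,P+Q]>0,\qquad M=v(P+Q).$$

Then

$$\sum s_i\ll S,\qquad \sum d_i=M\le2\mu+2S.\tag{8.}$$

A point $p$ of $C\cap D$ lies on exactly two components. Let $\nu_p$ be their intersection multiplicity there. For a set $I$ of components, let $\tau(I)$ be the sum of $\nu_p-1$ over the points where two members of $I$ meet. Let $\tau$ be its value for the set of all components.

Now $\sum\nu_p=\mu-O(S)$. At most $O(S)$ of these points lie on $\mathcal B$, and a point outside $\mathcal B$ with $\nu_p=1$ is a simple solution. Hence

$$\mu-N\le2\tau+O(S).\tag{9.}$$

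**The tangencies will be counted by a differential equation** which all the components satisfy. Choose a basis $\xi,\eta$ of the span of $dx/x$ and $dy/y$ such that neither form vanishes identically on any $\Gamma_i$. Let $R$ be a translate of $\lambda(P+Q)$, with real $\lambda>0$, and let $c\ge1$ be an integer. We consider symmetric differentials

$$E=\sum_kE_k(x,y)\,\xi^{c'-k}\eta^k,\qquad c'\le c,$$

where the Laurent polynomials $E_k$ have their exponents in $R$.

Let $H$ be the least divisor supported on $\mathcal B$ for which all these monomials are sections of $\mathcal O(H)$. By (6.), $0\le H\cdot\Gamma_i\le\lambda d_i$. The differential $E$ is a section of $\operatorname{Sym}^{c'}\Omega^1_X(\log\mathcal B)\otimes\mathcal O(H)$. Its pull-back to $\Gamma_i$ is therefore a section of a line bundle of degree at most

$$\kappa_i=\lambda d_i+cs_i.\tag{10.}$$

We say that $E$ *vanishes on* $\Gamma_i$ if this pull-back is zero.

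Near $p\in\Gamma_i$ choose coordinates $t,u$ with $\Gamma_i=\{u=0\}$, and with $\mathcal B=\{t=0\}$ if $p\in\mathcal B$. Put $\delta t=dt/t$ if $p\in\mathcal B$, and $\delta t=dt$ otherwise. After trivializing $\mathcal O(H)$,

$$E=\mathcal E(t,u,z)\,\delta t^{c'},\qquad z=du/\delta t,$$

with $\mathcal E$ holomorphic. Vanishing on $\Gamma_i$ means $\mathcal E(t,0,0)=0$. Along a second component $\Gamma_j$ through $p$ with $\nu_p\ge2$, we have

$$u=O(t^{\nu_p}),\qquad z=O(t^{\nu_p-1}).\tag{11.}$$

Thus if $E$ vanishes on $\Gamma_i$, its pull-back to $\Gamma_j$ has order at least $\nu_p-1$ at $p$. This says nothing when $E$ vanishes on both curves, and for that case we need the following.

*Suppose that $E$ vanishes on every member of $I$, and $\partial E/\partial\eta$ on none. Then, with $\kappa=\sum_I\kappa_i$,*

$$\tau(I)\ll\kappa+c\operatorname{area}R.\tag{12.}$$

The proof uses two known theorems.

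The first is Huh's (*Compositio Math.* 149 (2013), Theorem 1). On a smooth closed surface $U$ in an algebraic torus, a monomial with general complex exponents has exactly $e(U)$ critical points, all nondegenerate.

The second is the logarithmic Bogomolov–Miyaoka–Yau inequality. Let $V$ be a smooth affine surface carrying a nonzero logarithmic 2-form, and let $\overline V$ be a smooth completion with simple normal crossing boundary $\mathcal D$. Then

$$\operatorname{vol}(K_{\overline V}+\mathcal D)\le3e(V),\qquad\text{where }\operatorname{vol}L=\limsup_k\,2h^0(kL)/k^2.\tag{13.}$$

This is due to Miyaoka, Kobayashi and Langer. For the present form see Palka, *Exceptional singular $\mathbb Q$-homology planes*, arXiv:0909.0772, Corollary 2.5(ii) with Lemmas 2.3(v) and 2.8. Both theorems will be applied to each connected component and the results added.

**We begin with the Euler characteristic.** Put $F(x,y,\gamma)=\sum E_k\gamma^k$, $G=\gamma\,\partial F/\partial\gamma$, and

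$$U=\{(x,y,\gamma)\in(\mathbb C^*)^3:\ F=0,\ G\ne0\}.$$

This smooth affine surface is étale over $T$, and $(x,y,\gamma,G)$ embeds it as a closed surface in $(\mathbb C^*)^4$. Write $x_1,x_2,x_3$ for $x,y,\gamma$. The critical points of a general monomial $x_1^{a_1}x_2^{a_2}x_3^{a_3}G^{a_4}$ give isolated solutions of

$$F=0,\qquad a_kG+a_4x_k\frac{\partial G}{\partial x_k}=\ell\,x_k\frac{\partial F}{\partial x_k}\quad(k=1,2,3).$$

After a general translation of the multiplier $\ell$, these solutions lie in $(\mathbb C^*)^4$. The exponents of the equations lie in $R\times[0,c]\times[0,1]$. Kushnirenko's bound for isolated solutions, which is $4!$ times the volume, gives $e(U)\le24c\operatorname{area}R$.

Each member $\Gamma_i$ of $I$ lifts to a closed curve in $U$ by $\gamma=\eta/\xi$. The lifts are integral curves of the nowhere vanishing form $\eta-\gamma\xi$, so they are smooth and disjoint. The lift of $\Gamma_i$ contains, as an open subset, the part of $\Gamma_i$ outside $\mathcal B$ and outside the zeros of $\xi$, $\eta$ and $\partial E/\partial\eta$. By (10.), its Euler characteristic is at least $-O(\kappa_i)$. The complement $V$ of the lifts in $U$ is affine and carries the logarithmic form $\xi\wedge\eta$, and

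$$e(V)\le24c\operatorname{area}R+O(\kappa).\tag{14.}$$

**We next show that tangencies make the volume large.** For $p\in\Gamma_i$ let $\sigma$ be the order of $\mathcal E_z(t,0,0)$ at $t=0$. These functions form a section of

$$\mathcal O(H-\Gamma_i)|_{\Gamma_i}\otimes\Omega^1_{\Gamma_i}(\log\mathcal B)^{\otimes(c'-1)}.$$

The section is nonzero, because by hypothesis the tangent direction of $\Gamma_i$ is in general a simple root of $E$. So the sum of all $\sigma$, over all members of $I$, is at most $\kappa$.

Write $\mathcal E=u\mathcal E_0+t^\sigma\mathcal E_1(t)z+z^2\mathcal E_2$ with $\mathcal E_1(0)\ne0$. Substituting $u=t^{2\sigma}u_1$ and $z=t^\sigma z_1$ gives

$$t^{-2\sigma}\mathcal E=u_1\mathcal E_0+\mathcal E_1z_1+z_1^2\mathcal E_2.\tag{15.}$$

By the implicit function theorem, the zeros of (15.) near the origin form a single holomorphic sheet $z_1=z_1(t,u_1)$. It contains the lift $u_1=z_1=0$ of $\Gamma_i$. If another member of $I$ passes through $p$ with $\nu_p\ge2\sigma+2$, then by (11.) its lift lies on the same sheet.

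For each member $\Gamma_i$ of $I$ and each $p\in\Gamma_i$, blow up the first $2\sigma$ successive points of $\Gamma_i$ at $p$. A centre required by two curves is blown up only once. This gives a surface $X_1$ after $r\le2\kappa$ blow-ups. Near every point of the strict transform of $\Gamma_i$, the corresponding $u_1$ is holomorphic on $X_1$ and vanishes at that point.

Let $Y_1\to X_1$ be the normalization in the function fields of the components of $U$. Each sheet (15.) defines a local section of this finite map outside a proper analytic subset. The section extends over that subset by Riemann's theorem. Since $Y_1$ is normal, hence locally irreducible, the map is a local isomorphism along the section. Thus $Y_1\to X_1$ is a local isomorphism along each completed lift, and it maps that lift isomorphically onto the strict transform of $\Gamma_i$.

Let $Y$ be a resolution of $Y_1$ which leaves the smooth part unchanged. Let $\widetilde C,\widetilde D\subset Y$ be the unions of the lifts coming from $C$ and from $D$. Each centre lies on at most two smooth components, so

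$$\widetilde C^2+\widetilde D^2\ge-\sum_Is_i-2r\ge-5\kappa.$$

Suppose that two members of $I$ meet at $p$, and that $r_p$ centres lie over $p$. Let $\sigma$ refer to the member contained in $C$. If $\nu_p\ge r_p+2\sigma+2$, the two lifts meet over $p$ with multiplicity at least $\nu_p-r_p$. In every case, therefore, $p$ contributes at least $\nu_p-1-r_p-2\sigma$ to $\widetilde C\cdot\widetilde D$. Hence $\widetilde C\cdot\widetilde D\ge\tau(I)-4\kappa$. The effective $\mathbb Q$-divisor $L=\frac12(\widetilde C+\widetilde D)$ then satisfies, by Riemann–Roch,

$$4\operatorname{vol}L\ge4L^2\ge2\tau(I)-13\kappa.\tag{16.}$$

It remains to compare $L$ with $K_{\overline V}+\mathcal D$. Let $W$ be a prime divisor on any smooth birational model of $Y$. I claim that

$$\operatorname{ord}_W\widetilde C\le\operatorname{ord}_W(\xi\wedge\eta)+1.$$

If the centre of $W$ is not contained in $\widetilde C$, this says only that $\xi\wedge\eta$ is logarithmic. Otherwise we may compute locally on $X_1$. There, $\xi\wedge\eta$ divided by an equation of $C$ has at most simple poles along a divisor with simple normal crossings. Such a form has at most a simple pole along any $W$, which proves the claim.

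The same inequality holds for $\widetilde D$, and so for $L$. If $W$ is the closure of a curve in $V$, it is also a curve on $Y$, different from the lifts, so that $\operatorname{ord}_WL=0$. Consequently, for even $k$, multiplication by $(\xi\wedge\eta)^k$ embeds $H^0(Y,kL)$ in $H^0(\overline V,k(K_{\overline V}+\mathcal D))$. By (13.), $\operatorname{vol}L\le3e(V)$. Now (14.) and (16.) give (12.).

**The differential equation can now be chosen.** For a set $I$ of components put $s=\sum_Is_i$ and $d=\sum_Id_i$. We prove by induction on the size of $I$ that

$$\tau(I)\le K_1s+K_2\,d\sqrt{s/M},\tag{17.}$$

with absolute constants $K_1,K_2$.

For nonempty $I$ take $\lambda=\sqrt{8s/M}$ and $c=\lceil\lambda d/s\rceil$. Then $\operatorname{area}R=4s$ and $\kappa\le2cs$. By averaging over translations, $R$ can be placed so as to contain at least $4s$ lattice points. The differentials of degree $c$ then depend on at least $4s(c+1)$ coefficients. Vanishing on all members of $I$ imposes at most $\sum_I(\kappa_i+1)\le2cs+s$ linear conditions. So there is such a differential $E\ne0$.

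Let $k_i$ be the least $k$ for which $\partial^kE/\partial\eta^k$ does not vanish on $\Gamma_i$. Either $1\le k_i\le c$ or $k_i=\infty$. There are three kinds of pairs of components.

*One component has $k_i=\infty$.* The product of the equations of all such components divides every $E_k$. Hence the sum of their polygons fits in a translate of $R$. These pairs contribute to $\tau(I)$ at most $[R,\sum_IP_j]=\lambda d\le\kappa$.

*The two have $k_i<k_j<\infty$.* Then $\partial^{k_i}E/\partial\eta^{k_i}$ vanishes on $\Gamma_j$ but not on $\Gamma_i$. By (10.) and (11.), these pairs contribute at most $\kappa_i$ for each fixed $i$, and at most $\kappa$ in all.

*Both belong to one class $I_k=\{\Gamma_i:k_i=k\}$ with $k$ finite.* Applying (12.) to $\partial^{k-1}E/\partial\eta^{k-1}$ gives $\tau(I_k)\le K_0cs$, with $K_0$ absolute.

If $c=1$, there is at most one finite class, and (17.) holds with $K_1=4+K_0$. If $c\ge2$, then $cs\le2\lambda d\le6d\sqrt{s/M}$. At most three classes have $\sum_{I_k}s_i>s/4$, and for them we use the bound $K_0cs$. The others are proper subsets of $I$, and for them we use the induction hypothesis. This gives

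$$\tau(I)\le6(4+3K_0)\,d\sqrt{s/M}+K_1s+\tfrac12K_2\,d\sqrt{s/M},$$

which is (17.) with $K_2=12(4+3K_0)$.

From (8.), (9.) and (17.) we obtain $\mu-N\ll S+\sqrt{(\mu+S)S}$. This is (4.) when $\mu\ge S$. When $\mu\le S$, it suffices to note that $\mu-N\le\mu\le\sqrt{\mu S}$.

**To prove (5.)** we substitute the roots of one equation in the other, as in Minding's rule, and estimate the cancellation that can occur. Write $f,\theta$ in the form (1.), (2.), with Laurent polynomials as coefficients. If $m=0$, then $\mu\le n|P|$, so suppose $m\ge1$. Let $\alpha_1,\dots,\alpha_m$ be the roots of $f$ with respect to $y$.

For two distinct nonzero Puiseux series at a place $p$, put

$$\langle\alpha,\alpha'\rangle_p=\max\bigl(0,\operatorname{ord}_p(\alpha/\alpha'-1)\bigr).$$

This is the excess of $\operatorname{ord}_p(\alpha-\alpha')$ over $\min(\operatorname{ord}_p\alpha,\operatorname{ord}_p\alpha')$. Everything rests on the following estimate.

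*Let $Z$ be a compact Riemann surface with meromorphic functions $x,y$, where $x$ is nonconstant and $y\,f(x,y)\not\equiv0$. Let $Z^\circ$ be the complement of a finite set, with $\chi=-e(Z^\circ)>0$. Suppose that on $Z^\circ$ the functions $y,\alpha_1,\dots,\alpha_m$ are finite and nonzero, and that the $\alpha_i$ are locally holomorphic with distinct values. Put $\nu_p=\max_i\langle y,\alpha_i\rangle_p$. Then*

$$\sum_{p\in Z^\circ}\max(0,\nu_p-1)+\sum_{p\notin Z^\circ}\nu_p\ll\chi.\tag{18.}$$

The constant does not depend on $m$. To achieve this we use the Poincaré metrics, of curvature $-1$, of the surfaces $F_z=\mathbb C^*\setminus\{\alpha_1(z),\dots,\alpha_m(z)\}$.

**These metrics admit charts of uniform size.** Let $z$ be the coordinate of a universal covering of $Z^\circ$ by the unit disc $\Delta$, and let $y_0\in F_0$. I claim that there are an absolute $r_0>0$, an open set $\mathcal U$ with

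$$\{|z|<r_0,\ |w|<\tfrac12\}\subset\mathcal U\subset\{|z|<r_0,\ |w|<2\},$$

and a holomorphic function $\Phi$ on $\mathcal U$ with $\Phi(0,0)=y_0$, having two properties. First, $(z,w)\mapsto(z,\Phi)$ is a covering of $\{(z,y):|z|<r_0,\ y\in F_z\}$. Second, the metric of $F_z$ becomes $e^{\varphi(z,w)}|dw|$, where $\varphi$ is smooth near $(0,0)$ and its derivatives of orders $0$ to $3$ at that point are $O(1)$.

By Słodkowski's extension theorem (*Proc. Amer. Math. Soc.* 111 (1991)), there are quasiconformal maps $H_z$ of the sphere, holomorphic in $z\in\Delta$, with $H_0=\mathrm{id}$ and $H_z(F_0)=F_z$. Their Beltrami coefficients depend holomorphically on $z$ and have norm at most $|z|$ (Bers and Royden, *Acta Math.* 157 (1986)). Lift these to coefficients $b_z$ on $\Delta$ by a universal covering $\pi:\Delta\to F_0$ with $\pi(0)=y_0$.

Let $J_{z,z'}$ be the quasiconformal map fixing $0,1,\infty$ whose coefficient is $b_z$ in $\Delta$, and the reflection of $b_{\overline{z'}}$ outside $\Delta$. By the Ahlfors–Bers theorem it is holomorphic in $(z,z')$. By compactness of normalized quasiconformal maps, it tends to the identity as $(z,z')\to0$, at a rate independent of all the data. By symmetry, $J_{z,\bar z}$ preserves $\Delta$. For $w\in J_{z,0}(\Delta)$ put

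$$\Phi(z,w)=H_z\circ\pi\circ J_{z,0}^{-1}(w),\qquad \Psi(z,z',w)=J_{z,z'}\circ J_{z,0}^{-1}(w).$$

Both functions are continuous. They are holomorphic in $w$, because the Beltrami coefficients agree. They are also holomorphic in the parameters along each graph $w=J_{z,0}(w_0)$. Hence they are holomorphic in all the variables.

Take $\mathcal U=\{|z|<r_0,\ w\in J_{z,0}(\Delta)\}$. For small $r_0$ this set has the required size, and $|\Psi-w|\le\frac1{10}$ for $|z|,|z'|<r_0$ and $|w|<\frac12$. The map $(z,\Phi)$ is topologically $\mathrm{id}\times\pi$, so it is a covering. Finally, $\Psi(z,\bar z,\cdot)$ maps $J_{z,0}(\Delta)$ conformally onto $\Delta$, so that

$$e^{\varphi(z,w)}=\frac{2|\Psi_w|}{1-|\Psi|^2}(z,\bar z,w).$$

Cauchy's estimates give the bounds on $\varphi$, and the claim follows.

**We now measure the motion of $y$ relative to the roots.** In any local holomorphic coordinates $(z,w)$, with $z$ on the base, put

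$$\mathcal A=-\varphi_{z\bar w}/\varphi_{w\bar w},\qquad\text{where }\varphi_{w\bar w}=\tfrac14e^{2\varphi}.$$

The vector $\partial_z+\mathcal A\partial_w$ spans the orthogonal complement of the fibres for the form $i\partial\bar\partial\varphi$. So its direction does not depend on the coordinates. At the centre of one of our charts, $\mathcal A$ and its first derivatives are $O(1)$.

Let $Z^*$ be $Z^\circ$ without the finitely many points where $y$ equals a root. Using $w=\log y$, define on $Z^*$ the smooth $(1,0)$-form

$$\omega=\omega_z\,dz=d\log y-\mathcal A\,dz.$$

Let $\Lambda|d\log y|$ be the metric of $F_z$ at $y(z)$, and let $\rho|dz|$ be the Poincaré metric of $Z^\circ$. With $d^c=i(\bar\partial-\partial)$, put

$$h=\Lambda/\rho,\qquad s=h|\omega_z|,\qquad\vartheta=d\arg\omega_z+d^c\log h.$$

The function $s$ and, where $s\ne0$, the form $\vartheta$ are independent of the coordinate $z$. Fix a smooth nondecreasing function $\beta$ which is $0$ near $0$ and $1$ on $[1,\infty)$. Then

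$$\Omega=d\bigl(\beta(s)\vartheta\bigr)-dd^c\log h=\beta'(s)\,ds\wedge\vartheta-\bigl(1-\beta(s)\bigr)dd^c\log h$$

is a smooth 2-form on $Z^*$ which vanishes where $s>1$. I claim that

$$\Omega\ge-O(1)\cdot(\text{Poincaré area form of }Z^\circ).\tag{19.}$$

Take a point with $s\le1$, and a chart centred over it at the value of $y$. There $y$ is represented by a holomorphic function $w(z)$. The coefficient $\omega_z$ equals $w'-\mathcal A$ times a nonvanishing holomorphic function of $z$, and $\Lambda$ equals $e^\varphi$ divided by the modulus of that function. Since $s\le1$, we have $w'(0)=O(1)$. Hence, at $z=0$,

$$h\,|\partial_{\bar z}\omega_z|=\frac{e^\varphi}{\rho}\,\bigl|\mathcal A_{\bar z}+\mathcal A_{\bar w}\overline{w'}\bigr|=O(1),\qquad\partial_z\partial_{\bar z}\log h=O(1).$$

The second derivative $w''$, which may be large, enters neither expression. Now write

$$\frac{ds}s+i\vartheta=\frac{d\omega_z}{\omega_z}+2\,\partial\log h=a\,dz+b\,d\bar z.$$

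Then $s|b|=h|\partial_{\bar z}\omega_z|=O(1)$, and $ds\wedge\vartheta=s(|a|^2-|b|^2)\,\frac i2dz\wedge d\bar z$. Since $\beta'\ge0$ and $\beta'(s)/s$ is bounded, (19.) follows.

**Stokes's theorem converts (19.) into (18.).** Let $g$ be the genus of $Z$, and choose a nonzero meromorphic form $\varpi_z\,dz$ on $Z$. Away from its zeros and poles,

$$\Omega=d\bigl(\beta(s)\vartheta-d^c\log(h|\varpi_z|)\bigr),$$

and the form in parentheses is globally defined. Remove a small disc around each $p\in Z\setminus Z^*$. The integral of $\Omega$ over the remainder is

$$2\pi(2g-2)+\sum_p\oint\bigl(d^c\log h-\beta(s)\vartheta\bigr).\tag{20.}$$

Here each integral is taken counterclockwise over a circle $|t|=\varepsilon$, where $t$ is a coordinate centred at $p$, and $h$ is formed with respect to $t$.

Let $\Lambda_0(\zeta)|d\log\zeta|$ be the Poincaré metric of $\mathbb C\setminus\{0,1\}$. By the Schwarz lemma, $\Lambda\ge\Lambda_0(y/\alpha_i)$ for every $i$. Recall that $1/\Lambda_0$ has the order of $|\zeta-1|\log(1/|\zeta-1|)$ near $1$, and of $\bigl|\log|\zeta|\bigr|$ near $0$ and $\infty$.

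Suppose first that $p\in Z^\circ$. For one root $\alpha$, the function $\zeta=y/\alpha$ takes the value $1$ at $p$ with multiplicity $\nu_p$. Centre a chart at a nearby point. The function $\Phi(z,0)/\alpha(z)$ omits $0,1,\infty$ for $|z|<r_0$. By the Schwarz lemma, its logarithmic derivative at $0$ is $O(1/\Lambda_0(\zeta))$. Moreover, the bound on $\mathcal A$ shows that $\omega$ differs there from $d\log y-d\log\Phi(z,0)$ by $O(1/\Lambda)\,dz$. Thus, with a constant that may now depend on the data,

$$\omega=d\log\zeta+O\bigl(|t|^{\nu_p}\log(1/|t|)\bigr)\,dt.$$

It follows that $s\to\infty$ at $p$, and that $\omega_t$ has winding number $\nu_p-1$. For small $\varepsilon$, the term of $p$ in (20.) is therefore $-2\pi(\nu_p-1)$.

Suppose next that $p\notin Z^\circ$. In a chart centred sufficiently near $p$, the function $y$ meets no root over $|z|<r_0$. So $w(z)$ extends to this whole disc, where it is bounded by $2$. Hence $w'(0)$ and $w''(0)$ are $O(1)$. Since

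$$\vartheta=d\arg(w'-\mathcal A)+d^c(\varphi-\log\rho),$$

the form $s\vartheta$, and therefore also $\beta(s)\vartheta$, is bounded near $p$ in the Poincaré metric. The Poincaré length of the circle tends to $0$, so $\oint\beta(s)\vartheta\to0$.

On the other hand, the inequality $\Lambda\ge\Lambda_0(y/\alpha_i)$ and the behaviour of $\rho$ at a cusp give

$$\log h\ge\bigl(\nu_p-1-o(1)\bigr)\log(1/|t|).$$

Now $\oint d^c\log h$ is $2\pi$ times the derivative, with respect to $\log\varepsilon$, of the mean of $\log h$ on the circle. So along some sequence $\varepsilon\to0$, the term of $p$ is at most $-2\pi(\nu_p-1)+o(1)$.

The area of $Z^\circ$ is $2\pi\chi$, and $\chi$ is $2g-2$ plus the number of punctures. Thus (19.) and (20.) yield

$$-O(\chi)\le\chi-\sum_{p\in Z^\circ\setminus Z^*}(\nu_p-1)-\sum_{p\notin Z^\circ}\nu_p,$$

which is (18.).

**It remains to deduce (5.).** At a place $p$ of a curve in $T$ on which $x$ is nonconstant, put

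$$t_p=\min_i\operatorname{ord}_p(A_iy^{m-i}),\qquad u_p=\min_{a\in P}\operatorname{ord}_p(x^{a_1}y^{a_2}).$$

If $x(p)$ is $0$ or $\infty$, then $t_p=u_p$. Otherwise $u_p=\min(0,m\operatorname{ord}_py)$, and so $u_p\le t_p\le u_p+\operatorname{ord}_p(A_0A_m)$. Gauss's lemma, applied to $f=A_0\prod(y-\alpha_i)$, gives

$$t_p=\operatorname{ord}_pA_0+\sum_i\min(\operatorname{ord}_py,\operatorname{ord}_p\alpha_i).\tag{21.}$$

First apply this on the nonvertical components of $C$. At a place where $y=\alpha_j$, it gives

$$\operatorname{ord}_p(y\,\partial f/\partial y)=t_p+\sum_{i\ne j}\langle\alpha_j,\alpha_i\rangle_p.$$

The left sides have sum zero. Put $\delta(a)=\sum_{i\ne j}\langle\alpha_j,\alpha_i\rangle_a$ for $a\in\mathbb P^1$, the sum being over ordered pairs. By (6.),

$$\sum_a\delta(a)\le[P,P]=v(P).\tag{22.}$$

Let $\Sigma$ consist of $0,1,\infty$, the zeros of $A_0A_m$, and the remaining points with $\delta(a)>0$. At the last, $\delta(a)$ is the order of the discriminant, hence an integer. Also $A_0A_m$ has at most $b(P)$ zeros in $\mathbb C^*$, counted with multiplicity. So $\Sigma$ has $O(|P|)$ elements.

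Now let $Z$ be the normalization of a component of $D$, with Newton polygon $Q_Z$. Let $N_Z$ be the number of its places in $T$ at which $f$ has a simple zero.

Suppose that $x$ has degree $n_Z\ge1$ on $Z$. Form $Z^\circ$ by removing $x^{-1}(\Sigma)$ and the zeros and poles of $y$, and put $\chi_Z=-e(Z^\circ)$. By (21.),

$$\operatorname{ord}_pf=t_p+\sum_i\langle y,\alpha_i\rangle_p.$$

If the largest term $\nu_p$ of this sum belongs to $\alpha_j$, every other term is at most $\langle\alpha_j,\alpha_i\rangle_p$. By (22.), these other terms total at most $n_Zv(P)$ over all $p$. Using (6.) and then (18.), we find

$$[P,Q_Z]=\sum_p(\operatorname{ord}_pf-u_p)\le n_Z\bigl(b(P)+v(P)\bigr)+\sum_p\nu_p\le N_Z+O\bigl(n_Z|P|+\chi_Z\bigr).$$

Here $\sum n_Z=n$, and $\sum\chi_Z\ll|Q|+n|P|$ by the preliminary counts.

The other components of $D$ are lines $x=a$. Each contributes to $\mu$ the number $m=\sum\operatorname{ord}_p(x-a)$, summed over the places of $C$ above $a$. For all these lines together, the terms exceeding $1$ total at most twice the number of zeros of $dx/x$ on the nonvertical components of $C$, which is $O(|P|)$. Only $O(|P|)$ places lie outside $T$ or at singular points of $C$. Every remaining term is a transversal intersection, and is counted in the corresponding $N_Z$.

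Adding, we get $\mu\le\sum N_Z+O(|Q|+(n+1)|P|)$. A place counted in $\sum N_Z$ is a simple solution unless it lies at a singular point of $D$, and by (7.) at most $v(Q)$ places do so. This proves (5.).

**As an example**, take the case of Finck's rule, which Minding treats in his postscript. Here every $A_i$ has degree $m'$ and every $B_j$ has degree $n'$, with $m,n,m',n'\ge1$. Then $\mu=mn'+nm'$, and $S$ lies between $S'=mm'+nn'$ and $4S'$. Let $\mathcal L$ be the greatest value of $\mu-\deg\psi$ for such equations without common or repeated factors. Then

$$\tfrac12\min(\mu,S')\ \le\ \mathcal L\ \ll\ \min\Bigl(\mu,\ \sqrt{\mu S'},\ S'\min(m,n,m',n')\Bigr).\tag{23.}$$

The upper bound follows from (4.) and (5.). For the lower bound we use two pairs, each of which has resultant $\pm1$ and no repeated factors:

$$f_1=y^k-1,\qquad\theta_1=(y^k-1)x^{n'}+1,\qquad k=\min(m,n);$$

$$f_1=y^m+(x^ky-1)(y^{m-1}+1),\qquad\theta_1=x^ky-1,\qquad k=\min(m',n').$$

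Multiply $f_1$ and $\theta_1$ by general polynomials so as to reach the prescribed degrees. Then translate $y$ by a general constant, which gives every coefficient its full degree and leaves $\psi$ unchanged. The resultant is multiplicative, and the upper limit $mn'+nm'$ is additive over factors. So the first pair loses at least $kn'$ from the degree, and the second at least $km$. Since the two equations may be exchanged, $\mathcal L$ is at least each of

$$\min(m,n)\max(m',n')\qquad\text{and}\qquad\max(m,n)\min(m',n').$$

The sum of these two numbers is either $\mu$ or $S'$, which proves (23.). Thus $\mathcal L/\mu\to0$ if and only if $S/\mu\to0$. When one of the four degrees is bounded, $\mathcal L$ has exactly the order $\min(\mu,S)$.

Repeated factors must be excluded. The equations

$$(x+1)(y-1)^m=0,\qquad(y-1)x^{n'}+1=0$$

have $\mu=mn'+1$ and $S'=m+n'$, but $\psi=\pm(x+1)$. Characteristic zero is also needed. If $q>1$ is a power of the characteristic, the equations $y=x+x^q$ and $x=y-y^q$ have $[P,Q]=q^2-1$ and $S=2q+2$. Yet they imply $x^{q^2}=0$, so that $N=0$.

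**Postscript.** The nearest refinements of Minding's rule are those of Philippon and Sombra (*Adv. Math.* 218 (2008)) and of Mondal (*How many zeroes?*, Springer 2021; arXiv:2612.05084). They give sharper upper limits, with criteria for equality. Mondal (arXiv:2502.18276) also describes an inductive procedure for computing the loss in a given system. The multiplicity of a single solution in $T$ has been bounded by Koiran and Skomra (arXiv:1904.00702), by Bihan, Dickenstein and Forsgård (arXiv:2402.08410), and by Mousseau (arXiv:2610.35037). The inequalities (4.) and (5.) instead bound the whole loss, at infinity and at all multiple solutions together, by the polygons alone.

The nearest lower bounds come from Diophantine approximation over function fields. Corvaja and Zannier (arXiv:math/0512074) bound the multiple zeros of a fixed polynomial along a variable curve in $T$. The strong $abc$ theorem of Yamanoi (*Acta Math.* 192 (2004)) and McQuillan, expounded by Gasbarri in arXiv:0811.3153, yields for fixed $f$ at least $(1-\varepsilon)\mu-O(|Q|)-O_{f,\varepsilon}(n+1)$ distinct solutions. In (5.) the loss $\varepsilon\mu$ is absent, and the dependence on $f$ is linear in $|P|$. In (4.) both equations may grow in all their degrees. For two graphs $y=R_1(x)$, $x=R_2(y)$ of rational functions, an error $O(S)$ already follows from Fatou's theorem that every parabolic basin contains a critical point.

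Several of the devices used above are borrowed. Lifting curves by their slopes to a surface of low degree follows Ellenberg, Solymosi and Zahl (*New bounds on curve tangencies and orthogonalities*, Discrete Analysis 2016), and auxiliary differential equations go back to Kolchin and Osgood. Sakai, and Orevkov and Zaidenberg (arXiv:alg-geom/9507005), used the inequality (13.) to restrict the singularities of plane curves. The charts come from Bers's simultaneous uniformization, and $\partial_z+\mathcal A\partial_w$ is the horizontal lift of Siu and Schumacher. Ulmer and Urzúa (*Transversality of sections on elliptic surfaces*) counted tangencies by the indices of a smooth $(1,0)$-form, in the case of the Betti foliation.
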